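\documentclass[a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=red,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fr}{\mathrm{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
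\title{Zero-Temperature Quenches of the Sherrington--Kirkpatrick Model\\ Open a Pseudogap of Exponent Exactly One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the Sherrington--Kirkpatrick (SK) spin glass is quenched to zero temperature, simulations show that the fraction of spins with local field smaller than $x$ is proportional to $x^2$. This \emph{linear pseudogap} is a basic example of marginal stability in glasses. It does not follow from local optimality, so it must be produced by the dynamics. In this paper, we prove matching upper and lower bounds of order $x^2$, with universal constants, for zero-temperature Glauber dynamics and for greedy descent. Both follow from a general theorem: every approximate local minimum that is found with $o(N^2)$ adaptive linear measurements of the $N\times N$ coupling matrix has a linear pseudogap. No continuity or stability of the algorithm is assumed. The proof tracks a leave-one-out correction to the local fields along the whole run of the algorithm, and bounds it at each time by a conditional first moment.
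\end{abstract}

\section{Introduction}\label{sec:intro}
Glasses with long-range interactions tend to come to rest in states that are only just stable. The usual sign of this is a \emph{pseudogap}: the density of elementary excitations vanishes at zero energy as a power law. Pseudogaps are seen in electron glasses, spin glasses and jammed packings, where they govern the response to small perturbations \citep{efros1975,muller2015}. The standard model for the phenomenon is the spin glass of \citet{sherrington1975}.

\paragraph{Background: local fields in the SK model}
Let $J$ be a symmetric $N\times N$ matrix with zero diagonal and independent entries $J_{ij}\sim\mathcal N(0,1/N)$ for $i<j$. A configuration $\sigma\in\{\pm1\}^N$ has energy $H(\sigma)=-\frac12\sigma^\top J\sigma$. The \emph{stability} of spin $i$ is
\[
m_i(\sigma)=\sigma_i(J\sigma)_i ,
\]
and flipping that spin changes the energy by $2m_i(\sigma)$. Writing $t_\pm=\max\{\pm t,0\}$, we define
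\begin{equation}\label{eq:F-Delta}
F_\sigma(x)=\frac1N\sum_{i=1}^N\one\{m_i(\sigma)\le x\},\qquad
\Delta(\sigma)=\frac1N\sum_{i=1}^N\big(m_i(\sigma)\big)_- .
\end{equation}
Thus $\sigma$ is a local minimum of $H$ exactly when $\Delta(\sigma)=0$. A \emph{quench} starts from a configuration independent of $J$ and repeatedly flips a spin of negative stability. Simulations with several update rules find that, at late times,
\begin{equation}\label{eq:conjecture}
F_\sigma(x)\asymp x^2\qquad\text{for small }x
\end{equation}
\citep{parisi2003,eastham2006,horner2007}, and the same law appears along the hysteresis loop \citep{pazmandi1999,yan2015}. In the physics notation, the density of local fields behaves as $x^\theta$ with $\theta=1$.

\paragraph{The challenge: local optimality is not enough}
The classical argument for the upper bound in \eqref{eq:conjecture} applies to states that are stable against flipping many spins at once, such as the ground state \citep{thouless1977,palmer1979}. A quench only enforces stability against single flips, and this implies neither half of \eqref{eq:conjecture}. The count of all local minima gives a positive density of fields at zero, that is, $F_\sigma(x)\asymp x$ \citep{roberts1981,eastham2006}. In the other direction, there are configurations in which all but $o(N)$ spins have stability above a positive constant \citep{dandi2023,minzer2024}. A proof must therefore use the way in which the state was reached. This is difficult to do directly, because the update rule is discontinuous and the mean-field equations have a memory term that extends over the entire past.

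\paragraph{Our contribution: matching bounds for every subquadratic algorithm}
We address the following question:
\begin{quote}
Does a quench of the SK model open a pseudogap, is the exponent equal to one, and why does the answer not depend on the update rule?
\end{quote}
We prove that the law \eqref{eq:conjecture} is forced by the limited information that a quench has about $J$. If an algorithm makes $Q$ adaptive linear measurements of $J$ and outputs $\sigma$, then with high probability
\[
c\,x^2\le F_\sigma(x)\le C x^2
\]
for all $x\le 1$ that exceed a constant multiple of $\Delta(\sigma)^{1/3}$ and of a fixed power of $(Q+N)/N^2$ (Theorem~\ref{th:general}). The constants are universal. We deduce \eqref{eq:conjecture} for zero-temperature Glauber dynamics and greedy descent in the limit $N\to\infty$ followed by $t\to\infty$ (Theorem~\ref{th:limit}). For Glauber dynamics the result extends to $N^{1-\epsilon}$ sweeps and to scales $x$ that are polynomially small in $N$ (Theorem~\ref{th:quench}). To our knowledge, neither inequality has appeared in the literature for these dynamics.

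\subsection{Additional Related Literature}\label{sec:literature}
The closest rigorous work is that of \citet{huang2025}. They prove that low-degree polynomial algorithms cannot find configurations of the SK model whose stabilities are bounded away from zero, and they prove a similar statement for Langevin dynamics in spherical models. Their argument compares the outputs on correlated instances, in the tradition of the overlap gap property \citep{gamarnik2021}. It excludes a hard gap. It does not show that a pseudogap opens, and it does not identify the exponent. \citet{dandi2025} derive mean-field equations for block-sequential dynamics of the SK model over bounded times. In physics, \citet{eastham2006}, \citet{horner2007}, \citet{muller2015} and \citet{yan2015} explain \eqref{eq:conjecture} through drift--diffusion models for the fields and through the stability of avalanches.

Our proof uses two earlier ideas. The first is the count of local minima by \citet{tanaka1980} and \citet{bray1980}, treated rigorously by \citet{addario2019}, in which the sum over configurations factorizes once a single scalar is fixed. The second is to condition a Gaussian matrix on the history of an algorithm \citep{bolthausen2014,bayati2011} and then compute moments under the conditional law \citep{bolthausen2019,ding2019}. We carry out such a count at every time in the run of an arbitrary algorithm, and follow the scalar continuously down to zero.

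\section{Leave-One-Out Fields Along a Run}\label{sec:method}
In this section, we describe the class of algorithms and state the inequality behind both bounds. All proofs are in the appendix. The letter $C$ denotes a universal constant that may change from line to line.

\subsection{Framework}
A \emph{$Q$-query algorithm} has a random seed independent of $J$. For $q=1,\dots,Q$, it chooses a matrix $D_q$ and receives the exact value of $\tr(D_qJ)$. It then outputs $\sigma\in\{\pm1\}^N$. Each $D_q$, and the output, may be any measurable function of the seed and the previous answers. In particular, one local field $(J\tau)_i$ costs one query.

Our main examples are two quenches $(\sigma^{(t)})_{t\ge0}$, with $\sigma^{(0)}$ independent of $J$. At each step we select an index $i$ and flip spin $i$ if $m_i(\sigma^{(t)})<0$. The selection rules are
\[
\textnormal{Glauber:}\quad i\text{ uniform on }\{1,\dots,N\},\qquad\qquad
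\textnormal{Greedy:}\quad i=\arg\min_j m_j(\sigma^{(t)}),
\]
with ties broken by the smallest index. A \emph{sweep} consists of $N$ steps.

\subsection{Known and Unknown Parts of the Output}\label{sec:path}
Fix a $Q$-query algorithm with output $\sigma$, and set
\begin{equation}\label{eq:parameters}
S=Q+N,\qquad x_0=(S/N^2)^{1/640},\qquad \delta=x_0^4,\qquad\lambda=\delta^{16}.
\end{equation}
Then $S=\lambda^{10}N^2$ and $N\ge\lambda^{-10}$. We have not tried to optimize the exponents.

\begin{assumption}\label{asm:budget}
We have $x_0\le c_0$, where $c_0>0$ is a sufficiently small universal constant.
\end{assumption}

It is convenient to add a diagonal and one extra coordinate to $J$. Let $n=N+1$. Let $G$ be a symmetric $n\times n$ matrix with $G_{ij}=J_{ij}$ for $i<j\le N$, whose remaining entries are independent centered Gaussians of variance $1/N$ off the diagonal and $2/N$ on it. Configurations are padded with a zero in coordinate $n$. On $\R^n$ we use
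\[
\langle a,b\rangle=\frac1N\sum_{i=1}^na_ib_i,\qquad\|a\|^2=\langle a,a\rangle,
\]
and we let $e=(0,\dots,0,\sqrt N)$, so that $\|e\|=1$. The operator and Frobenius norms of matrices are the usual ones.

After the algorithm stops, we append the $N$ queries $(G\sigma)_i$, $i\le N$. Each of the $S$ queries is the Frobenius inner product of $G$ with a symmetric matrix supported on the first $N$ coordinates. Let $P_s$ be the orthogonal projection onto the span of the first $s$ of these matrices. With $G'$ an independent copy of $G$, and $\E'$ the expectation over $G'$ alone, define
\[
R_s=G-P_sG,\qquad K_s=\E'\big[(P_sG')^2\big].
\]
Here $R_s$ is the part of $G$ that is still unseen at time $s$, and $\langle u,K_su\rangle$ measures how much of the product $Gu$ has been seen. We use $K_s$ to split the \emph{final} output into an unknown part $u_s$ and a known part $v_s$:
\begin{equation}\label{eq:split}
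u_s^\circ=\lambda^4(K_s+\lambda^4I)^{-1}\sigma,\qquad
\beta_s=\langle u_s^\circ,\sigma-u_s^\circ\rangle^{1/2},\qquad
u_s=u_s^\circ-\beta_se,\qquad v_s=\sigma-u_s .
\end{equation}
The extra coordinate serves to make $u_s$ and $v_s$ orthogonal. The two quantities that we track are
\begin{equation}\label{eq:y-chi}
y_s=\|u_s\|,\qquad \chi_s=\frac{\langle u_s,R_su_s\rangle}{2y_s^2}.
\end{equation}

\begin{lemma}\label{lem:path}
Suppose Assumption~\ref{asm:budget} holds.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item For all $s$, we have $\langle u_s,v_s\rangle=0$ and $\langle u_s,K_su_s\rangle\le\lambda^4/4$.
\item The sequence $y_s$ is positive and nonincreasing, with $y_0=1$, $y_S\le\lambda^2$ and $y_s-y_{s+1}\le\delta$.
\item With probability at least $1-e^{-N^{3/4}}$, we have $|\chi_0-\frac1{2N}\sum_im_i(\sigma)|\le\lambda$, $\max_s|\chi_s|\le2$, and $|\chi_{s+1}-\chi_s|\le\delta$ whenever $y_s\ge\delta$.
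\end{enumerate}
\end{lemma}

\subsection{The Leave-One-Out Inequality}
The intuition for \eqref{eq:y-chi} is as follows. Seen from time $s$, the final field at site $i$ has the form $a_i+y_sg_i+\chi_s\sigma_i$, where $a_i$ is predictable and $g_i$ is standard Gaussian. The last term is the reaction of the other spins to spin $i$, so $a_i+y_sg_i$ is the field with that spin left out. The two possible stabilities of spin $i$ are then $\chi_s\pm(a_i+y_sg_i)$.

This suggests a definition. A pair of Borel functions $\Psi_0,\Psi_1:\R\to(0,\infty)$ is \emph{$(\chi,y)$-admissible} if, for $g\sim\mathcal N(0,1)$,
\begin{equation}\label{eq:admissible}
\E\big[\Psi_0(\chi+a+yg)+\Psi_1(\chi-a-yg)\big]\le1\qquad\text{for all }a\in\R .
\end{equation}
By averaging over $a$, such a pair is also $(\chi,y')$-admissible for every $y'\ge y$.

\begin{proposition}[Leave-One-Out Inequality]\label{prop:main}
Suppose Assumption~\ref{asm:budget} holds. Fix $\chi\in[-3,3]$, $y\in[\delta,1]$ and a $(\chi,y)$-admissible pair. With probability at least $1-2e^{-N^{3/4}}$, the following holds for every $s$ with $y_s\ge2y$ and $|\chi_s-\chi|\le\delta$. There exist $m'\in\R^N$ and $b\in\{0,1\}^N$ such that
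\begin{equation}\label{eq:main}
\frac1N\sum_{i=1}^N\big(m_i'-m_i(\sigma)\big)^2\le\delta^2,\qquad
\frac1N\sum_{i=1}^Nb_i\le2y_s^2,\qquad
\frac1N\sum_{i=1}^N\log\Psi_{b_i}(m_i')\le-\frac{\chi^2}2+\delta .
\end{equation}
\end{proposition}
\noindent The vector $b$ marks the spins whose final sign is predicted wrongly by the known part of $\sigma$.

\section{Query Complexity of Quenches}\label{sec:queries}
Table~\ref{tab:queries} lists the number of queries used by some common procedures. The only entry that needs an argument is greedy descent. A direct implementation reads all $N$ fields at every step, and so uses $N^2$ queries in one sweep. However, it is enough to follow the spins that are close to being selected.

\begin{table}[ht]
\centering
\begin{tabular}{l|c}
Procedure & Number of queries\\
\hline
$T$ sweeps of Glauber dynamics, at any temperatures & $TN$\\
$T$ matrix--vector products & $TN$\\
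$T$ sweeps of greedy descent & $25\,TN^2/\log N$\\
Exhaustive search & $N(N-1)/2$\\
\hline
\end{tabular}
\caption{Query cost in the framework of Section~\ref{sec:method}.}\label{tab:queries}
\end{table}

\begin{proposition}\label{prop:greedy}
For all sufficiently large $N$ and all integers $T\ge1$, there is an algorithm with at most $25\,TN^2/\log N$ queries that reproduces the first $TN$ steps of greedy descent with probability at least $1-N^{-2}$.
\end{proposition}

\section{Pseudogap Guarantees}\label{sec:guarantees}

\subsection{Guarantees for General Algorithms}
Our main result bounds $F_\sigma$ from both sides.

\begin{theorem}[Linear Pseudogap for Query Algorithms]\label{th:general}
There are universal constants $c_*,C_*>0$ such that the output $\sigma$ of any $Q$-query algorithm satisfies the following with probability at least $1-e^{-\sqrt N}$. For every $x$ with
\[
C_*\max\left\{\Delta(\sigma)^{1/3},\ \Big(\frac{Q+N}{N^2}\Big)^{1/640}\right\}\le x\le1,
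\]
we have
\begin{equation}\label{eq:pseudogap}
c_*x^2\le F_\sigma(x)\le C_*x^2 .
\end{equation}
\end{theorem}

The two inequalities come from different times in the run. For the upper bound, we choose $s$ with $y_s\asymp x$. The fields then still have to absorb noise of size $x$, which would make a constant fraction of the spins with stability below $x$ unstable. Only $O(x^2N)$ spins are undecided at that time, and they can repair only $O(x^2N)$ violations. For the lower bound, we choose $s$ with $\chi_s\asymp x$. A reaction of this size costs $N\chi_s^2/2$ in the exponent of the first moment. The cost has to be paid by the entropy of spins that are stable with either sign, and these spins have stability $O(x)$.

\paragraph{Why are the two restrictions on $x$ needed?}
If $\sigma$ is independent of $J$, then half of its spins are unstable, so the upper bound needs a condition on $\Delta(\sigma)$. The power $1/3$ is the natural one, since $x^2N$ spins of stability $-x$ contribute $x^3$ to $\Delta$. The order $N^2$ in the second restriction cannot be improved. With $N(N-1)/2$ queries, exhaustive search finds the gapped configurations of \citet{dandi2023}, and for these the lower bound fails.

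\subsection{Guarantees for Glauber Dynamics and Greedy Descent}
For a quench, the decrease of the energy shows that $\Delta$ is small at most times.

\begin{theorem}[Linear Pseudogap for Quenches]\label{th:quench}
Let $T\ge1$ be an integer. Set $r=(T/N)^{1/640}$ for Glauber dynamics and $r=(T/\log N)^{1/640}$ for greedy descent. There is a universal constant $C'$ such that, with probability at least $1-1/N$, the bounds \eqref{eq:pseudogap} hold for $\sigma=\sigma^{(t)}$, for all $t\le TN$ and all $x$ with
\[
C'\max\big\{\Delta(\sigma^{(t)})^{1/3},\,r\big\}\le x\le1 .
\]
Moreover, for both dynamics,
\begin{equation}\label{eq:dissipation}
\E\sum_{t\ge0}\Delta(\sigma^{(t)})\le\frac N2 .
\end{equation}
\end{theorem}
\noindent By \eqref{eq:dissipation}, the steps at which $C'\Delta(\sigma^{(t)})^{1/3}>x$ amount in expectation to $O(x^{-3})$ sweeps, however large $T$ and $N$ are. Once the dynamics has reached a local minimum, the condition on $\Delta$ holds automatically.

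\section{Limiting Behavior of the Field Distribution}\label{sec:limit}
The prediction \eqref{eq:conjecture} is usually stated for the distribution of fields in the thermodynamic limit. Let $\nu_{N,t}$ be the law of $m_i(\sigma^{(\lfloor tN\rfloor)})$ for a uniformly random index $i$, averaged over $J$ and over the dynamics. Here $t\ge0$ is measured in sweeps.

\begin{theorem}\label{th:limit}
Consider Glauber dynamics or greedy descent. Every sequence $N\to\infty$ has a subsequence along which $\nu_{N,t}$ converges weakly, for all $t\ge0$, to a limit $\nu_t$. Any such family $(\nu_t)_{t\ge0}$ is tight. Every weak limit point $\nu$ of $\nu_t$ as $t\to\infty$ is supported on $[0,\infty)$ and satisfies
\[
c_*x^2\le\nu([0,x])\le C_*x^2\qquad\text{for all }0<x<1 .
\]
\end{theorem}
\noindent Thus the pseudogap exponent is $\theta=1$ for both dynamics.

\section{Conclusion and Discussions}\label{sec:conclusion}
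We have shown that quenches of the SK model open a pseudogap and that its exponent is one. The proof uses only two properties of a quench: it approaches local optimality, and it reads a vanishing fraction of the information in $J$. This explains why different update rules give the same exponent.

Some finer questions remain. Our bounds concern the distribution function, and they do not show that $\nu$ has a density or determine its slope at zero. At finite $N$, they cover the absorbing state of Glauber dynamics only if it is reached within $o(N)$ sweeps, and that of greedy descent only if it is reached within $o(\log N)$ sweeps. We do not prove bounds on these absorption times. One also expects \eqref{eq:conjecture} to hold down to $x\asymp N^{-1/2}$, far below the scales that we reach. Finally, the proof relies on Gaussian couplings, and it would be useful to extend it to other distributions.

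\begin{thebibliography}{99}

\bibitem[Addario-Berry et~al.(2019)]{addario2019}
Addario-Berry, L., Devroye, L., Lugosi, G., and Oliveira, R.~I. (2019). Local optima of the Sherrington--Kirkpatrick Hamiltonian. \emph{J. Math. Phys.}, 60:043301.

\bibitem[Anderson(1955)]{anderson1955}
Anderson, T.~W. (1955). The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.}, 6:170--176.

\bibitem[Bayati and Montanari(2011)]{bayati2011}
Bayati, M. and Montanari, A. (2011). The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inform. Theory}, 57:764--785.

\bibitem[Bolthausen(2014)]{bolthausen2014}
Bolthausen, E. (2014). An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}, 325:333--366.

\bibitem[Bolthausen(2019)]{bolthausen2019}
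Bolthausen, E. (2019). A Morita type proof of the replica-symmetric formula for SK. In \emph{Statistical Mechanics of Classical and Disordered Systems}. Springer.

\bibitem[Bray and Moore(1980)]{bray1980}
Bray, A.~J. and Moore, M.~A. (1980). Metastable states in spin glasses. \emph{J. Phys. C}, 13:L469.

\bibitem[Dandi et~al.(2023)]{dandi2023}
Dandi, Y., Gamarnik, D., and Zdeborov\'a, L. (2023). Maximally-stable local optima in random graphs and spin glasses: phase transitions and universality. arXiv preprint.

\bibitem[Dandi et~al.(2025)]{dandi2025}
Dandi, Y., Gamarnik, D., Pernice, F., and Zdeborov\'a, L. (2025). Sequential dynamics in Ising spin glasses. arXiv preprint.

\bibitem[Ding and Sun(2019)]{ding2019}
Ding, J. and Sun, N. (2019). Capacity lower bound for the Ising perceptron. In \emph{Proc. 51st ACM Symposium on Theory of Computing}.

\bibitem[Eastham et~al.(2006)]{eastham2006}
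Eastham, P.~R., Blythe, R.~A., Bray, A.~J., and Moore, M.~A. (2006). Mechanism for the failure of the Edwards hypothesis in the Sherrington--Kirkpatrick spin glass. \emph{Phys. Rev. B}, 74:020406.

\bibitem[Efros and Shklovskii(1975)]{efros1975}
Efros, A.~L. and Shklovskii, B.~I. (1975). Coulomb gap and low temperature conductivity of disordered systems. \emph{J. Phys. C}, 8:L49.

\bibitem[Gamarnik(2021)]{gamarnik2021}
Gamarnik, D. (2021). The overlap gap property: a topological barrier to optimizing over random structures. \emph{Proc. Natl. Acad. Sci. USA}, 118(41).

\bibitem[Horner(2007)]{horner2007}
Horner, H. (2007). Time dependent local field distribution and metastable states in the SK-spin-glass. \emph{Eur. Phys. J. B}, 60:413--422.

\bibitem[Huang and Sellke(2025)]{huang2025}
Huang, B. and Sellke, M. (2025). Strong low degree hardness for stable local optima in spin glasses. arXiv preprint.

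\bibitem[Minzer et~al.(2024)]{minzer2024}
Minzer, D., Sah, A., and Sawhney, M. (2024). On perfectly friendly bisections of random graphs. \emph{Ann. Probab.}, 52.

\bibitem[M\"uller and Wyart(2015)]{muller2015}
M\"uller, M. and Wyart, M. (2015). Marginal stability in structural, spin, and electron glasses. \emph{Annu. Rev. Condens. Matter Phys.}, 6:177--200.

\bibitem[Palmer and Pond(1979)]{palmer1979}
Palmer, R.~G. and Pond, C.~M. (1979). Internal field distributions in model spin glasses. \emph{J. Phys. F}, 9:1451.

\bibitem[Parisi(2003)]{parisi2003}
Parisi, G. (2003). On the statistical properties of the large time zero temperature dynamics of the SK model. \emph{Fractals}, 11:161--171.

\bibitem[P\'azm\'andi et~al.(1999)]{pazmandi1999}
P\'azm\'andi, F., Zar\'and, G., and Zim\'anyi, G.~T. (1999). Self-organized criticality in the hysteresis of the Sherrington--Kirkpatrick model. \emph{Phys. Rev. Lett.}, 83:1034.

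\bibitem[Roberts(1981)]{roberts1981}
Roberts, S.~A. (1981). Metastable states and `innocent' replica theory in an Ising spin glass. \emph{J. Phys. C}, 14:3015.

\bibitem[Sherrington and Kirkpatrick(1975)]{sherrington1975}
Sherrington, D. and Kirkpatrick, S. (1975). Solvable model of a spin-glass. \emph{Phys. Rev. Lett.}, 35:1792.

\bibitem[Tanaka and Edwards(1980)]{tanaka1980}
Tanaka, F. and Edwards, S.~F. (1980). Analytic theory of the ground state properties of a spin glass. I. Ising spin glass. \emph{J. Phys. F}, 10:2769.

\bibitem[Thouless et~al.(1977)]{thouless1977}
Thouless, D.~J., Anderson, P.~W., and Palmer, R.~G. (1977). Solution of `Solvable model of a spin glass'. \emph{Philos. Mag.}, 35:593--601.

\bibitem[Vershynin(2018)]{vershynin2018}
Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

\bibitem[Yan et~al.(2015)]{yan2015}
Yan, L., Baity-Jesi, M., M\"uller, M., and Wyart, M. (2015). Dynamics and correlations among soft excitations in marginally stable glasses. \emph{Phys. Rev. Lett.}, 114:247208.

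\end{thebibliography}

\appendix

\section{Details for the Query Cost of Greedy Descent}\label{app:greedy}

\begin{proof}[Proof of Proposition~\ref{prop:greedy}]
Let $\ell=\lceil N^{1/4}\rceil$, $h=2\ell N^{-2/5}\le4N^{-3/20}$ and $k=\lceil20N/\log N\rceil$.

{\bf Step 1.} We claim that, with probability at least $1-N^{-2}$, we have $\max_{ij}|J_{ij}|\le N^{-2/5}$ and no configuration has $k$ stabilities in an interval of length $2h$. The first property fails with probability at most $N^2e^{-N^{1/5}/2}$. When it holds, all stabilities lie in $[-N,N]$, so it suffices to test a fixed family of at most $N^2$ intervals of length $4h$. For fixed $\tau$, the vector $(m_i(\tau))_i$ is Gaussian with covariance $((N-2)I+\one\one^\top)/N\succeq I/2$. Hence $k$ given coordinates lie in a given interval of length $4h$ with probability at most $(4h)^k\le e^{-2N}$, for large $N$. A union bound over configurations, sets of coordinates and intervals gives $4^NN^2e^{-2N}$, which proves the claim.

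{\bf Step 2.} Divide the run into blocks of $\ell$ steps. At the start of a block, query all $N$ fields. Let $m_{(\ell)}$ be the $\ell$th smallest stability, and let $\mathcal C=\{i:m_i\le m_{(\ell)}+2h\}$. On the event of Step~1, we have $|\mathcal C|\le\ell+k$, and each field changes by at most $h$ within the block. Before each step of the block, one of the $\ell$ initially least stable spins has not yet been flipped, and its stability is at most $m_{(\ell)}+h$. By induction, the spins outside $\mathcal C$ have not been flipped, and their stabilities exceed $m_{(\ell)}+h$. So the greedy choice lies in $\mathcal C$, and it is enough to query the fields in $\mathcal C$ at each step. The total cost is at most $(TN/\ell+1)N+TN(\ell+k)\le25\,TN^2/\log N$ for large $N$. Outside the event of Step~1, the algorithm stops if it exhausts this budget.
\end{proof}

\section{Proofs}\label{app:proofs}

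Let $\cF_s$ be generated by the seed and the first $s$ answers. We will use the following standard facts; see \citet{vershynin2018} for Gaussian concentration, Gaussian comparison and Sudakov's inequality.

\begin{enumerate}[label=(G\arabic*),itemsep=2pt]
\item\label{G:cond} The matrix $\sqrt{N/2}\,G$ is a standard Gaussian vector in the space of symmetric matrices with the Frobenius inner product. By induction on $s$, given $\cF_s$ the matrix $P_sG$ is known and $R_s$ has the law of $G'-P_sG'$. The increment $P_{s+1}G-P_sG$ is either zero or $\sqrt{2/N}\,\gamma W$, where $W$ is $\cF_s$-measurable, $\|W\|_\Fr=1$, and $\gamma$ is standard normal given $\cF_s$.
\item\label{G:cov} For fixed $a,b\in\R^n$, we have $\E[(Ga)(Gb)^\top]=\langle a,b\rangle I+ba^\top/N$.
\item\label{G:chi} If $V$ is a sum of at most $k$ squares of variables that are successively conditionally standard normal, then $\Prob(V>t)\le2^{k/2}e^{-t/4}$.
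\item\label{G:conc} If $X$ is a centered Gaussian matrix whose covariance operator is at most $2/N$ times the identity, then $\Prob(\|X\|_\op>\E\|X\|_\op+t)\le e^{-Nt^2/4}$. The same holds for the largest eigenvalue. Since that of $G$ has mean at most $2\sqrt{n/N}\le3$, we get $\Prob(\|G\|_\op>4)\le2e^{-N/4}$.
\item\label{G:net} (Sudakov's inequality.) For any $n\times n$ matrix $B$ and any $t>0$, the set $\{Bz:\|z\|\le2\}$ contains a $t$-net for $\|\cdot\|$ with at most $\exp(C\|B\|_\Fr^2/t^2)$ points.
\end{enumerate}

\subsection{Proofs of the leave-one-out results}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
If $(W_j)$ is an orthonormal basis of the range of $P_s$, then $K_s=\frac2N\sum_jW_j^2$. It follows that
\begin{equation}\label{eq:K}
K_0=0,\qquad 0\preceq K_{s+1}-K_s\preceq\frac2NI,\qquad \tr K_s\le\frac{2S}N,\qquad K_s\preceq\E G^2\preceq2I,\qquad K_se=0 .
\end{equation}

{\bf Part (a).} The number $\langle u_s^\circ,\sigma-u_s^\circ\rangle=\lambda^4\langle\sigma,K_s(K_s+\lambda^4I)^{-2}\sigma\rangle$ lies in $[0,1/4]$, so $\beta_s$ is well defined. Both $u_s^\circ$ and $\sigma$ are orthogonal to $e$, and so $\langle u_s,v_s\rangle=\beta_s^2-\beta_s^2=0$. The second claim holds because $K_se=0$ and $\lambda^8\kappa/(\kappa+\lambda^4)^2\le\lambda^4/4$ for all $\kappa\ge0$.

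{\bf Part (b).} By (a), $y_s^2=\langle\sigma,u_s\rangle=\lambda^4\langle\sigma,(K_s+\lambda^4I)^{-1}\sigma\rangle$. This is positive, nonincreasing in $s$, and equal to $1$ at $s=0$. Take an orthonormal basis of $\R^N$ whose first vector is parallel to $\sigma$. In this basis, the appended queries span the symmetric $N\times N$ matrices supported on the first row and column. Hence $K_S\succeq\sigma\sigma^\top/N$, and $y_S^2\le\lambda^4$. By the resolvent identity and \eqref{eq:K}, $\|u_{s+1}^\circ-u_s^\circ\|\le2/(N\lambda^4)\le2\lambda^6$. Therefore $|\beta_{s+1}^2-\beta_s^2|\le6\lambda^6$, and
\begin{equation}\label{eq:u-step}
\|u_{s+1}-u_s\|\le5\lambda^3\le\delta .
\end{equation}

{\bf Part (c).} Let $\Omega$ be the event that
\begin{equation}\label{eq:Omega}
\max_s\|R_s\|_\op\le4,\qquad\max_s\|R_{s+1}-R_s\|_\op\le\lambda,\qquad
\|P_SG\|_\Fr^2\le\frac{20S}N,\qquad\frac1N\sum_{i=1}^NG_{ii}^2\le\lambda^2 .
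\end{equation}
Adding an independent centered Gaussian to a centered Gaussian can only decrease the probability of a symmetric convex set \citep{anderson1955}. So \ref{G:cond} and \ref{G:conc} give $\Prob(\|R_s\|_\op>4)\le2e^{-N/4}$. By \ref{G:cond}, each increment exceeds $\lambda$ with probability at most $2e^{-\lambda^2N/4}$. By \ref{G:chi}, each of the last two conditions fails with probability at most $e^{-N}$. Since $S\le N^2$ and $\lambda^2N\ge N^{4/5}$, we obtain $\Prob(\Omega^c)\le e^{-N^{3/4}}$.

On $\Omega$, clearly $|\chi_s|\le2$. Also $\chi_0=\frac1{2N}\sum_{i\le N}(m_i(\sigma)+G_{ii})$, which gives the bound on $\chi_0$. Finally, for $\|R\|_\op\le4$ and nonzero $u,u'$,
\begin{equation}\label{eq:rayleigh}
\left|\frac{\langle u,Ru\rangle}{2\|u\|^2}-\frac{\langle u',Ru'\rangle}{2\|u'\|^2}\right|
\le4\left\|\frac u{\|u\|}-\frac{u'}{\|u'\|}\right\|\le\frac{8\|u-u'\|}{\|u\|}.
\end{equation}
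With \eqref{eq:u-step}, this gives $|\chi_{s+1}-\chi_s|\le40\lambda^3/\delta+\lambda/2\le\delta$ when $y_s\ge\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\xi$ be a standard Gaussian vector in $\R^n$, independent of everything else. Let $\Omega'=\Omega\cap\{\|\xi\|\le2\}$, with $\Omega$ as in \eqref{eq:Omega}. By \ref{G:chi}, $\Prob(\|\xi\|>2)\le e^{-N/2}$. The output $\sigma$ need not be determined at time $s$, so we will take a union bound over its possible values $\tau$.

{\bf Step 1.} We first discretize the known part. Fix $s$ and let $B=K_s(K_s+\lambda^4I)^{-1}+ee^\top/N$, so that $v_s=B(\sigma+\beta_se)$. By \eqref{eq:K}, $\|B\|_\op\le1$ and $\|B\|_\Fr^2\le\lambda^{-4}\tr K_s+1\le3\lambda^6N$. By \ref{G:net}, there is an $\cF_s$-measurable set $\cV_s$ of vectors of norm at most $2$ such that
\begin{equation}\label{eq:net-V}
|\cV_s|\le e^{C\lambda^2N}\qquad\text{and}\qquad\min_{v\in\cV_s}\|v-v_s\|\le\lambda^2 .
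\end{equation}
For $v\in\cV_s$, let $\cT(s,v)$ be the $\cF_s$-measurable set of those $\tau\in\{\pm1\}^N$ for which $u=\tau-v$ satisfies
\begin{equation}\label{eq:class}
y\le\|u\|\le2,\qquad|\langle u,v\rangle|\le2\lambda^2,\qquad\langle u,K_su\rangle\le4\lambda^4 .
\end{equation}
If $y_s\ge2y$ and $\|v-v_s\|\le\lambda^2$, then $\sigma\in\cT(s,v)$. This follows from Lemma~\ref{lem:path}(a), together with $\|u_s-v_s\|=1$ and $K_s\preceq2I$.

In Steps 2--5 we fix $s$ and $v\in\cV_s$, and all expectations and covariances are conditional on $\cF_s$. We write $R=R_s$, $P=P_s$ and $\cT=\cT(s,v)$.

{\bf Step 2.} Next we reveal a noisy copy of $Gv$, and check that it carries little information about $Gu$. Let $Y=Gv+\lambda\xi$, let $\cH$ be generated by $\cF_s$ and $Y$, and set
\[
M=\E[R\mid\cH],\qquad A=\E[M^2],\qquad\widehat G=PG+M .
\]
The matrices $M$ and $G-\widehat G=R-M$ are centered Gaussian, and the second is independent of $Y$.

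Let $\tau\in\cT$ and $u=\tau-v$. By \ref{G:cond} and \ref{G:cov}, the cross-covariance of $Ru$ and $Y$ is
\[
\Gamma=\langle u,v\rangle I+\frac{vu^\top}N-\E'\big[\big((PG')u\big)\big((PG')v\big)^\top\big].
\]
The first two terms have squared Frobenius norm at most $4\lambda^4n$ and $16$. By Cauchy--Schwarz applied to each row, that of the third is at most
\[
\big\|\Cov\big((PG')v\big)\big\|_\op\cdot\tr\Cov\big((PG')u\big)\le8N\langle u,K_su\rangle\le32\lambda^4N .
\]
So $\|\Gamma\|_\Fr^2\le C\lambda^4N$. Since $\Cov(Mu)=\Gamma\Cov(Y)^{-1}\Gamma^\top$ and $\Cov(Y)\succeq\lambda^2I$, we get
\begin{equation}\label{eq:A-small}
\langle u,Au\rangle=\frac1N\tr\Cov(Mu)\le C\lambda^2 .
\end{equation}
Write $\rho=\|u\|$. Using \ref{G:cov} once more,
\begin{equation}\label{eq:deficit}
\Sigma:=\rho^2I+\frac{uu^\top}N-\Cov\big((G-\widehat G)u\big)=\Cov\big((PG')u\big)+\Cov(Mu)\succeq0,
\qquad\tr\Sigma\le C\lambda^2N .
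\end{equation}

{\bf Step 3.} We now control the conditional mean $\widehat G$, uniformly over $\tau\in\cT$. The pair $(\sqrt{N/2}\,R,\xi)$ is a standard Gaussian vector in its range, and its conditional mean given $Y$ is its projection onto a subspace of dimension $n$. Hence $\frac N2\|M\|_\Fr^2$ is bounded by a chi-square variable with $n$ degrees of freedom. This gives $\tr A\le4$ and, by \ref{G:chi}, $\Prob(\|M\|_\Fr^2>20)\le e^{-N}$.

Let $\Pi$ be the spectral projection of $A$ for the interval $[0,\lambda]$, and let $X=\Pi M\Pi$. Then $\E X^2\preceq\Pi A\Pi$, so $\tr[(\E X^2)^2]\le4\lambda$. Write $X=\sum_jg_jX_j$ with independent standard normal $g_j$ and fixed symmetric $X_j$. Wick's formula and the inequality $\tr(X_jX_kX_jX_k)\le\tr(X_j^2X_k^2)$ give
\[
\E\tr X^4\le3\tr[(\E X^2)^2]\le12\lambda .
\]
So $\E\|X\|_\op\le2\lambda^{1/4}$. The covariance of $M$ is dominated by that of $R$, so \ref{G:conc} applies to $X$. Therefore the $\cH$-measurable event
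\[
\cE(s,v)=\big\{\|PG\|_\Fr^2\le20S/N,\ \ \|M\|_\Fr^2\le20,\ \ \|X\|_\op\le3\lambda^{1/4}\big\}
\]
satisfies
\begin{equation}\label{eq:E-prob}
\Prob\big(\Omega\setminus\cE(s,v)\big)\le e^{-N}+e^{-\sqrt\lambda N/4}.
\end{equation}

This event has two consequences. First, for $\tau\in\cT$, \eqref{eq:A-small} gives $\|u-\Pi u\|^2\le C\lambda$, and so
\begin{equation}\label{eq:M-small}
|\langle u,Mu\rangle|\le4\|X\|_\op+4\|M\|_\op\|u-\Pi u\|\le C\lambda^{1/4}=C\delta^4 .
\end{equation}
Second, $\|\widehat G\|_\Fr^2\le CS/N$. By \ref{G:net}, the set $\{\widehat Gz:\|z\|\le2\}$ has an $\cH$-measurable $\lambda$-net $\cW$ with $|\cW|\le e^{C\lambda^8N}$.

{\bf Step 4.} In this step, we bound the probability that a single $\tau\in\cT$ violates \eqref{eq:main}. We condition on $\cH$ and assume $\cE(s,v)$. For $i\le N$, let $\widehat\sigma_i\in\{\pm1\}$ be the sign of $v_i$, with either choice at zero, and let $b_i(\tau)=\one\{\tau_i\ne\widehat\sigma_i\}$. If $b_i(\tau)=1$ then $|u_i|\ge1$, so
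\begin{equation}\label{eq:b}
\frac1N\sum_{i=1}^Nb_i(\tau)\le\rho^2 .
\end{equation}
Let $\cB(\tau)$ be the event that $\Omega'$ holds, that
\begin{equation}\label{eq:chi-close}
\left|\frac{\langle u,(G-\widehat G)u\rangle}{2\rho^2}-\chi\right|\le2\delta,
\end{equation}
and that
\begin{equation}\label{eq:violate}
\prod_{i=1}^N\Psi_{b_i(\tau)}(m_i')>e^{N(\delta-\chi^2/2)}
\end{equation}
for every $m'\in\R^N$ with $\frac1N\sum_i(m_i'-m_i(\tau))^2\le\delta^2$.

Choose $w\in\cW$ within distance $\lambda$ of $\widehat Gu$, and let $\bar\rho^2$ be the smallest multiple of $\lambda^2$ that is at least $\rho^2$. Introduce auxiliary vectors $\zeta\sim\mathcal N(0,\Sigma)$ and $\zeta'\sim\mathcal N(0,(\bar\rho^2-\rho^2)I)$, independent of each other and of $(G,\xi)$. By \eqref{eq:deficit} and Markov's inequality, $\|\zeta\|+\|\zeta'\|\le C\lambda$ with probability at least $1/2$. Define
\[
Z=(G-\widehat G)u+\zeta\sim\mathcal N\Big(0,\ \rho^2I+\frac{uu^\top}N\Big),\qquad
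\widetilde\chi=\frac{\langle u,Z\rangle}{2\rho^2},\qquad
\widetilde m_i=\tau_i(Y+w+Z+\zeta')_i .
\]
Suppose that $\cB(\tau)$ holds and that $\|\zeta\|+\|\zeta'\|\le C\lambda$. Since $\rho\ge\delta$, we have $|\widetilde\chi-\chi|\le3\delta$. Moreover,
\[
G\tau=Y-\lambda\xi+\widehat Gu+(G-\widehat G)u\qquad\text{and}\qquad m_i(\tau)=\tau_i(G\tau)_i-G_{ii}.
\]
So $\frac1N\sum_i(\widetilde m_i-m_i(\tau))^2\le C\lambda^2\le\delta^2$, and \eqref{eq:violate} holds for $m'=\widetilde m$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\Prob(\cB(\tau)\mid\cH)\le2e^{-N(\delta-\chi^2/2)}\,
\E\left[\one\{|\widetilde\chi-\chi|\le3\delta\}\prod_{i=1}^N\Psi_{b_i(\tau)}(\widetilde m_i)\ \middle|\ \cH\right].
\end{equation}

We compare the law of $Z$ with the product measure $\mathcal N(\chi u,\rho^2I)$. The two laws differ only in the direction of $u$. The Euclidean coordinate of $Z$ in that direction is $2\widetilde\chi\rho\sqrt N$. Its law is $\mathcal N(0,2\rho^2)$ in the first case and $\mathcal N(\chi\rho\sqrt N,\rho^2)$ in the second. The density of the first law with respect to the second is therefore
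\[
\frac1{\sqrt2}\exp\Big(-N\widetilde\chi^2+\frac N2(2\widetilde\chi-\chi)^2\Big)
=\frac1{\sqrt2}\exp\Big(N(\widetilde\chi-\chi)^2-\frac{N\chi^2}2\Big).
\]
Under the product measure, $Y+w+Z+\zeta'$ has the law $\mathcal N(a+\chi\tau,\bar\rho^2I)$, where $a=Y+w-\chi v$. Thus \eqref{eq:markov} gives
\begin{equation}\label{eq:one-tau}
\Prob(\cB(\tau)\mid\cH)\le2e^{-N(\delta-9\delta^2)}\prod_{i=1}^N\E_g\,\Psi_{b_i(\tau)}\big(\chi+\tau_i(a_i+\bar\rho g)\big).
\end{equation}

{\bf Step 5.} We sum over $\tau$. Group the elements of $\cT$ according to $(w,\bar\rho)$, which gives at most $5\lambda^{-2}|\cW|$ groups. Within a group, $a$ and $\bar\rho$ are fixed. The sum of the product in \eqref{eq:one-tau} over \emph{all} $\tau\in\{\pm1\}^N$ equals
\[
\prod_{i=1}^N\E_g\Big[\Psi_0\big(\chi+\widehat\sigma_i(a_i+\bar\rho g)\big)+\Psi_1\big(\chi-\widehat\sigma_i(a_i+\bar\rho g)\big)\Big],
\]
which is at most $1$ by \eqref{eq:admissible}, because $\bar\rho\ge y$. Hence, on $\cE(s,v)$,
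\begin{equation}\label{eq:all-tau}
\sum_{\tau\in\cT}\Prob(\cB(\tau)\mid\cH)\le10\lambda^{-2}e^{C\lambda^8N}e^{-N(\delta-9\delta^2)}\le e^{-\delta N/2}.
\end{equation}

{\bf Step 6.} Finally, we take a union bound over $s$ and $v$. By \eqref{eq:net-V}, \eqref{eq:E-prob} and \eqref{eq:all-tau}, outside an event of probability
\[
e^{-N^{3/4}}+e^{-N/2}+(S+1)e^{C\lambda^2N}\Big(e^{-N}+e^{-\sqrt\lambda N/4}+e^{-\delta N/2}\Big)\le2e^{-N^{3/4}},
\]
the event $\Omega'$ and all the events $\cE(s,v)$ hold, and none of the events $\cB(\tau)$ occurs. Let $s$ satisfy $y_s\ge2y$ and $|\chi_s-\chi|\le\delta$. Choose $v\in\cV_s$ within distance $\lambda^2$ of $v_s$, and take $\tau=\sigma\in\cT(s,v)$. By \eqref{eq:rayleigh} and \eqref{eq:M-small}, the left side of \eqref{eq:chi-close} is at most $\delta+8\lambda^2/\delta+C\delta^2\le2\delta$. Since $\cB(\sigma)$ does not occur, \eqref{eq:violate} fails for some $m'$ with $\frac1N\sum_i(m_i'-m_i(\sigma))^2\le\delta^2$. Together with \eqref{eq:b} and $\rho^2\le(y_s+\lambda^2)^2\le2y_s^2$, this is \eqref{eq:main}.
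\end{proof}

\subsection{Proofs of the pseudogap bounds}

\begin{proof}[Proof of Theorem~\ref{th:general}]
The statement is empty unless $x_0\le1/C_*$. By taking $C_*$ large, we may therefore assume that $x_0$ is below any given universal constant, and in particular that Assumption~\ref{asm:budget} holds. Write $F=F_\sigma$ and $\Delta=\Delta(\sigma)$.

{\bf Step 1.} We construct three families of admissible pairs. Let $\epsilon=10^{-4}$ and $\omega(t)=\one\{|t|\le1\}-\epsilon e^{-|t|}$. Since
\[
\E\,\omega(a+g)\le\Prob(|g|\ge|a|-1)-\epsilon e^{-|a|}\,\E e^{-|g|},
\]
there is a universal $a_0$ such that $\E\,\omega(a+g)\le0$ for $|a|\ge a_0$. Let $\alpha=\frac14\Prob(g>a_0+1)$ and
\[
\Phi(t)=1+\alpha\,\omega(t)-\tfrac14\one\{t<-1\}.
\]
Considering $|a|\ge a_0$ and $|a|<a_0$ separately, we see that $\E\,\Phi(a+g)\le1$ for all $a$. Also $\Phi\ge1/2$, and by checking the ranges $t<-1$, $|t|\le1$ and $t>1$,
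\begin{equation}\label{eq:logPhi}
\log\Phi(t)\ge\frac\alpha2\one\{t\le1\}-2\alpha\epsilon e^{-t_+}-2t_- .
\end{equation}
Let $\chi\in[-3,3]$, $y\in[\delta,1]$ and $p\in(0,1/2]$ range over multiples of $\delta$. The families are as follows.
\begin{enumerate}[label=(\Roman*),itemsep=2pt]
\item\label{fam:upper} With $q(t)=p\,e^{-(t-2\chi)_+/y}$, let
\[
\Psi_0(m)=\Phi(m/y)\big(1-q(m)\big),\qquad\Psi_1(m)=\Phi\big((2\chi-m)/y\big)\,q(2\chi-m).
\]
Then $\Psi_0(t)+\Psi_1(2\chi-t)=\Phi(t/y)$, so the pair is $(\chi,y)$-admissible.
\item\label{fam:const} The constants $\Psi_0=1-\delta$ and $\Psi_1=\delta$ are $(\chi,\delta)$-admissible.
\item\label{fam:logistic} For $\chi>0$, let $\Psi_0(m)=\Psi_1(m)=\big(1+e^{(\chi-m)/(\vartheta\chi)}\big)^{-1}$, where $\vartheta\in(0,1]$ is a universal constant chosen in Step~4. Then $\Psi_0(\chi+t)+\Psi_1(\chi-t)=1$, so the pair is $(\chi,\delta)$-admissible.
\end{enumerate}
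There are at most $C\delta^{-3}\le N$ pairs in all. So, with probability at least $1-e^{-\sqrt N}$, the conclusion of Proposition~\ref{prop:main} holds for all of them, and Lemma~\ref{lem:path}(c) holds as well. The rest of the proof is deterministic on this event.

For a vector $m'$ as in \eqref{eq:main}, define $F'$ and $\Delta'$ by \eqref{eq:F-Delta} with $m'$ in place of $m(\sigma)$. By the Chebyshev and Cauchy--Schwarz inequalities, for all $t>0$,
\begin{equation}\label{eq:perturb}
F'(t)\le F(2t)+\delta^2/t^2,\qquad F(t)\le F'(2t)+\delta^2/t^2,\qquad\Delta'\le\Delta+\delta .
\end{equation}

{\bf Step 2.} We prove the upper bound. Let $x\ge\max\{x_0,\Delta^{1/3}\}$ and
\[
\Lambda=\sup_{z\ge x}F(z)/z^2\le x_0^{-2}.
\]
We show that $\Lambda$ is bounded by a universal constant, and we may assume $\Lambda\ge1000$. Choose $z\ge x$ with $F(z)\ge\Lambda z^2/2$, so that $z\le1/20$. Choose multiples of $\delta$
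\[
y\in[2z,3z],\qquad p\in\Big[\frac1{600\Lambda},\frac1{300\Lambda}\Big].
\]
By Lemma~\ref{lem:path}, there are $s$ with $y_s\in[2y,3y]$ and $\chi\in\delta\Z\cap[-3,3]$ with $|\chi-\chi_s|\le\delta$. Let $m'$ and $b$ be given by \eqref{eq:main} for family~\ref{fam:upper}. By \eqref{eq:perturb},
\begin{equation}\label{eq:inputs}
\frac1N\sum_ib_i\le18y^2,\qquad\Delta'\le y^3,\qquad F'(y)\ge\Big(\frac\Lambda{18}-1\Big)y^2,\qquad F'(t)\le5\Lambda t^2\ \text{ for }t\ge y .
\end{equation}
We have $\log(1-q)\ge-2q$ and $\log\Psi_1(m)\ge-\log(2/p)-m_-/y$. With \eqref{eq:logPhi}, this shows that for both $j=0$ and $j=1$,
\begin{equation}\label{eq:logPsi}
\log\Psi_j(m)\ge\frac\alpha2\one\{m\le y\}-2\alpha\epsilon e^{-m_+/y}-\frac{2m_-}y-2q(m)-j\log\frac4p .
\end{equation}
Splitting the real line into intervals of length $y$ and using \eqref{eq:inputs},
\begin{align*}
\frac1N\sum_ie^{-(m_i')_+/y}&\le\sum_{k\ge0}e^{-k}F'\big((k+1)y\big)\le30\Lambda y^2,\\
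\frac2N\sum_iq(m_i')&\le2p\sum_{k\ge0}e^{-k}F'\big(2|\chi|+(k+1)y\big)\le130\,p\Lambda(\chi^2+y^2)\le\frac{\chi^2+y^2}2 .
\end{align*}
We average \eqref{eq:logPsi} over the sites and compare with \eqref{eq:main}, which gives
\[
\frac\alpha2\Big(\frac\Lambda{18}-1\Big)y^2-60\alpha\epsilon\Lambda y^2-2y^2-\frac{\chi^2+y^2}2-18y^2\log(2400\Lambda)\le-\frac{\chi^2}2+\delta .
\]
The terms in $\chi^2$ cancel. Since $\delta\le y^2$ and $\frac1{36}-60\epsilon\ge\frac1{50}$, we are left with
\[
\alpha\Lambda/50\le4+18\log(2400\Lambda).
\]
Hence $\Lambda\le C_1$ for a universal constant $C_1\ge1000$. That is,
\begin{equation}\label{eq:upper}
F(z)\le C_1z^2\qquad\text{for all }z\ge\max\{x_0,\Delta^{1/3}\}.
\end{equation}

{\bf Step 3.} For the lower bound, we first find a time at which $\chi_s$ is of order $x$. Let $C_*\max\{x_0,\Delta^{1/3}\}\le x\le1$. If $F(x)\ge1/2$ there is nothing to prove. Otherwise $\frac1N\sum_im_i(\sigma)\ge x/2-\Delta\ge x/3$, and Lemma~\ref{lem:path}(c) gives $\chi_0\ge x/8$.

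Let $s_1$ be the last time with $y_{s_1}\ge2\delta$, so that $y_{s_1}\le3\delta$. Apply \eqref{eq:main} at time $s_1$ to family~\ref{fam:const}, with a multiple $\chi'$ of $\delta$ such that $|\chi'-\chi_{s_1}|\le\delta$. This gives
\[
\chi'^2/2\le\delta+2\delta+18\delta^2\log(1/\delta)\le4\delta .
\]
Hence $\chi_{s_1}\le4\sqrt\delta=4x_0^2<x/10$. Now fix $\chi\in\delta\Z\cap[x/10,x/8]$. Up to time $s_1$, the sequence $\chi_s$ moves in steps of size at most $\delta$. So there is $s\le s_1$ with $|\chi_s-\chi|\le\delta$, and it satisfies $y_s\ge2\delta$.

{\bf Step 4.} Apply \eqref{eq:main} at this time $s$ to family~\ref{fam:logistic}. We obtain $m'$ with
\begin{equation}\label{eq:logistic}
\frac{x^2}{200}\le\frac{\chi^2}2\le\delta+\frac1N\sum_{i=1}^N\log\Big(1+e^{(\chi-m_i')/(\vartheta\chi)}\Big).
\end{equation}
A term with $m_i'\le x/2$ is at most $2/\vartheta+(m_i')_-/(\vartheta\chi)$. A term with $kx/2<m_i'\le(k+1)x/2$, where $k\ge1$, is at most $e^{-k/\vartheta}$. By \eqref{eq:perturb} and \eqref{eq:upper}, the fraction of terms of the latter kind is at most $2C_1(k+1)^2x^2$. We fix $\vartheta$, depending only on $C_1$, so that
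\[
2C_1\sum_{k\ge1}(k+1)^2e^{-k/\vartheta}\le10^{-3}.
\]
If $C_*$ is large enough, then $\delta$ and $\Delta'/(\vartheta\chi)\le10(\Delta+\delta)/(\vartheta x)$ are both at most $10^{-3}x^2$. Then \eqref{eq:logistic} gives $F'(x/2)\ge10^{-3}\vartheta x^2$. By \eqref{eq:perturb},
\[
F(x)\ge F'(x/2)-4\delta^2/x^2\ge\vartheta x^2/2000 .
\]
This proves the theorem, with $c_*=\vartheta/2000$ and a sufficiently large $C_*\ge C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quench}]
The first statement is empty unless $r\le1/C'$, so we may assume that $N$ is large and $T\le N$. For Glauber dynamics, each $\sigma^{(t)}$ with $t\le TN$ is the output of a $TN$-query algorithm, and $(Q+N)/N^2\le2T/N$. For greedy descent, we use the algorithm of Proposition~\ref{prop:greedy}, for which $(Q+N)/N^2\le26T/\log N$. We apply Theorem~\ref{th:general} for each $t$. The total failure probability is at most $(TN+1)e^{-\sqrt N}+N^{-2}\le1/N$.

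For \eqref{eq:dissipation}, condition on $J$ and on the past. A Glauber step lowers the energy by $2\Delta(\sigma^{(t)})$ in expectation. A greedy step lowers it by $2\max_i(m_i(\sigma^{(t)}))_-\ge2\Delta(\sigma^{(t)})$. Since $\E H(\sigma^{(0)})=0$, it follows that
\[
2\,\E\sum_{t\ge0}\Delta(\sigma^{(t)})\le-\E\min_\tau H(\tau)\le N\sqrt{\log2}\le N .
\]
Here we used that the $2^N$ variables $H(\tau)$ are centered Gaussians of variance at most $N/2$.
\end{proof}

\subsection{Proof of the limiting result}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
For any configurations $\tau,\tau'$,
\[
\frac1N\sum_im_i(\tau)^2\le\|J\|_\op^2,\qquad
\frac1N\sum_i|m_i(\tau)-m_i(\tau')|\le2\|J\|_\op\|\tau-\tau'\| .
\]
We have $\E\|J\|_\op^2\le C$, and each step flips at most one spin. So the measures $\nu_{N,t}$ have uniformly bounded second moments, and in the Wasserstein distance
\[
W_1(\nu_{N,t},\nu_{N,t'})\le C\sqrt{|t-t'|+1/N}.
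\]
A diagonal argument gives the subsequential limits $\nu_t$, and the moment bound gives their tightness.

Let $d(t)=\int m_-\,d\nu_t(m)$. By uniform integrability, $d(t)$ is the limit of $\E\Delta(\sigma^{(\lfloor tN\rfloor)})$ along the subsequence. The function $d$ is uniformly continuous, and $\int_0^\infty d(t)\,dt\le1/2$ by \eqref{eq:dissipation} and Fatou's lemma. Hence $d(t)\to0$ as $t\to\infty$, and every limit point $\nu$ is supported on $[0,\infty)$.

Fix $x\in(0,1]$ and $t\ge0$, and let $\pi_t=(C'/x)^3d(t)$. By Theorem~\ref{th:quench} and Markov's inequality, the configuration $\sigma^{(\lfloor tN\rfloor)}$ satisfies \eqref{eq:pseudogap} at $x$ with probability at least $1-\pi_t-o(1)$ as $N\to\infty$. The portmanteau theorem then gives
\[
\nu_t\big((-\infty,x]\big)\ge c_*x^2(1-\pi_t),\qquad\nu_t\big((-\infty,x)\big)\le C_*x^2+\pi_t .
\]
Letting $t\to\infty$ and using the portmanteau theorem again, we get $\nu([0,x])\ge c_*x^2$ and $\nu([0,x))\le C_*x^2$. For $x<1$, we apply the second bound at $x'>x$ and let $x'\downarrow x$ to obtain $\nu([0,x])\le C_*x^2$.
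\end{proof}

\end{document}
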